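\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,bm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{BigThm}{Theorem}
\renewcommand{\theBigThm}{\Alph{BigThm}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\kk}{{\bm{k}}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GSpin}{\mathrm{GSpin}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\N}{N}

\begin{document}

\title[Heights of Kudla-Rapoport divisors at arbitrary CM points]{Heights of Kudla-Rapoport divisors for arbitrary CM fields, levels, and CM points}
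\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a formula of Gross-Zagier type on Shimura varieties for unitary groups of signature $(n-1,1)$ over any CM field. It equates the height of a CM point, measured by the arithmetic theta lift attached to a Hilbert cusp form of weight $n$, with the central derivative of a Rankin-Selberg integral. The level, the Schwartz functions and the CM point are arbitrary, and there is no error term at any prime. Bruinier, Howard and Yang treated a family of small CM points, at self-dual level, over imaginary quadratic fields of odd discriminant.

The main new tool is a distribution relation for the lifting lengths of special endomorphisms. It gives integral extensions of the special divisors that are linear in the Schwartz function and Hecke equivariant.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

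\section{Introduction}

Let $\kk\subset\C$ be a CM field with maximal totally real subfield $F$, and let $n\ge2$.

\subsection{Motivation: heights of small CM cycles}

Suppose for the moment that $F=\Q$ and that $\kk$ has odd discriminant. Bruinier, Howard and Yang \cite{BHY} attach to a harmonic Maass form $f$ of weight $2-n$ an arithmetic divisor $\widehat\Theta(f)$ on the Shimura variety of a self-dual hermitian lattice $L$ of signature $(n-1,1)$. An orthogonal splitting $L=L_0\oplus\Lambda$, with $L_0$ negative of rank one, gives a CM cycle $\mathcal Y$. If $f$ is invariant under the automorphisms of the discriminant form, they prove
\begin{equation}\label{bhy}
[\widehat\Theta(f):\mathcal Y]=-\deg_\C\mathcal Y\cdot L'(\xi(f),\theta_\Lambda,0).
\end{equation}

This formula has since been extended in several directions. On the same Shimura variety, \cite[Theorem B]{BHKRY} treats points with CM by the maximal order of $\kk\otimes F'$, where $F'$ is totally real of degree $n$ with discriminant prime to $2\operatorname{disc}(\kk)$. For orthogonal groups over $\Q$ and maximal lattices, \cite{AGHM1} treats small CM points of odd fundamental discriminant, and \cite{AGHM2} treats the big CM points of \cite{BKY} up to logarithms of bad primes. For $F\neq\Q$, Qiu \cite{Qiu} and Guo \cite{Guo} prove identities of generating series along small CM cycles. Both restrict the ramification of $\kk$ and use particular lattices at the nonsplit places, and both formulas contain remainders built from theta series. Our aim is one exact formula with none of these restrictions.

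\subsection{Statement of the main result}

Let $V$ be a hermitian space over $\kk$ of signature $(n-1,1)$ at the given embedding and $(n,0)$ at the other archimedean places. Let $X$ be its tower of Shimura varieties, and let $S(V)$ be the space of Schwartz functions on $V\otimes_\Q\A_f$.

For totally positive $\alpha\in F$ and $\varphi\in S(V)$ there is a special divisor on $X$. In Section \ref{s:div} we extend it to a divisor $\cZ(\alpha,\varphi)$ on a normal integral model, and we define $\cZ(0,\varphi)$ as well. When $\varphi$ is the characteristic function of a coset, $\cZ(\alpha,\varphi)$ is a moduli space of special endomorphisms. By Theorem \ref{thm:div} it is linear in $\varphi$, Hecke equivariant, and independent of all choices. For $\alpha\ne0$ it differs from the Zariski closure of its generic fiber only by components lying in the supersingular locus.

Let $g$ be a Hilbert cusp form of weight $n$ with values in $S(V)$, as in Section \ref{ss:forms}, and write $g=\xi(f)$. If $F=\Q$, then $f$ is a harmonic Maass form and $\xi$ is the operator of Bruinier-Funke. If $F\ne\Q$, then $f$ is a finite principal part and the relation $g=\xi(f)$ is defined by duality. In both cases every $g$ occurs. Section \ref{s:green} attaches to $f$ a linear combination $\widehat\Theta(f)$ of the $\cZ(\alpha,\varphi)$, endowed with an automorphic Green function.

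Now let $z$ be any CM point of $X$. The Hodge structure at $z$ splits as $W\oplus V_+$, where $V_+$ is the space of Hodge classes. The level structure identifies $S(V)$ with $S(W)\otimes S(V_+)$. The space $W$ is a hermitian line over a CM field $E\supset\kk$, and $[E:\kk]$ may be anything from $1$ to $n$. It determines an incoherent Eisenstein series $E_W(\tau,s)$ of weight one over the totally real subfield $E^+\subset E$. Restrict this series to a Hilbert modular form over $F$, and form the Petersson product
\[
L(g,z,s)=\big\langle E_W(\cdot,s)\otimes\theta_{V_+},\,g\big\rangle_{\mathrm{Pet}} .
\]
It vanishes at $s=0$. If $E=\kk$ it unfolds to the Rankin-Selberg convolution of $g$ and $\theta_{V_+}$.

Write $h_z$ for the absolute height of $z$. This is the arithmetic degree of the pullback to $\operatorname{Spec}\co_H$, divided by $[H:\Q]$, for any sufficiently large number field $H$.

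\begin{BigThm}\label{A}
For every $\kk$, $V$ and $g=\xi(f)$ as above, and for every CM point $z$ of $X$,
\[
h_z\big(\widehat\Theta(f)\big)=-\frac{1}{[E:\Q]}\,L'(g,z,0).
\]
\end{BigThm}

\begin{remark}
In the setting of \cite{BHY} we have $E=\kk$, $W=L_0\otimes\Q$, $V_+=\Lambda\otimes\Q$ and $[\,\cdot:\mathcal Y]=2\deg_\C\mathcal Y\cdot h_z$, so Theorem \ref{A} becomes (\ref{bhy}). The two versions of $\widehat\Theta(f)$ have the same generic fiber and the same Green function. Comparing Theorem \ref{thm:main} with \cite[Theorem 6.4 and Proposition 7.3]{BHY} shows that their degrees along $\mathcal Y$ agree term by term. We do not claim that our divisors agree with those on Kr\"amer's model at all points above the ramified primes.
\end{remark}

The proof computes no deformation ring explicitly. At a supersingular point, lifting lengths define functions on a $p$-adic quadratic space. The integrality of Borcherds products, proved by Howard and Madapusi Pera \cite{HM}, implies that suitable differences $\delta$ of such functions have Fourier transform $\widehat\delta=-\delta$. We use this twice. First, the level sets of a lifting length form a chain of even lattices, and a function $m$ of this kind is determined by $m+\widehat m$. This gives the distribution relation, which lets us replace any lattice by an $\co_E$-stable one. Second, for an $\co_E$-stable lattice the discrepancy between the geometric and analytic local terms is supported on an even lattice that is not self-dual, and then $\widehat\delta=-\delta$ forces $\delta=0$.

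Several ingredients are borrowed. Embedding into self-dual lattices is the method of \cite{MP,AGHM1}, and improper intersections are handled by the adjunction formula of \cite{BHY}. Viewing local discrepancies as Schwartz functions on nearby spaces, and separating theta series by weight, comes from \cite{YZZ,YZ}. The support argument is a form of the uncertainty principle used by Li and Zhang \cite{LZ}.

\subsection{Applications and further directions of study}

Theorem \ref{A} is deduced from an identity of generating series. Let $\widehat\cZ(\alpha,v,\varphi)$ be the special divisor endowed with Kudla's Green function.

\begin{BigThm}\label{B}
For every CM point $z$ of $X$ and every $\varphi\in S(V)$,
\[
\sum_{\alpha\in F}h_z\big(\widehat\cZ(\alpha,v,\varphi)\big)\,q^\alpha=-\frac1{[E:\Q]}\,\big(E_W'(\tau,0)\otimes\theta_{V_+}(\tau)\big)(\varphi).
\]
In particular, the left hand side is a Hilbert modular form of weight $n$.
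\end{BigThm}

By Theorem \ref{A}, the heights of CM points with respect to $\widehat\Theta(f)$ depend only on $g$. We do not prove the stronger statement that the arithmetic divisor class of $\widehat\Theta(f)$ depends only on $g$. Nor do we compactify the integral models when $F=\Q$, as CM points do not meet the boundary.

\subsection{Notation and terminology}

A hermitian space over $\kk$ is also a quadratic space over $\Q$, with $Q(x)=\Tr_{F/\Q}\langle x,x\rangle$ and $[x,y]=Q(x+y)-Q(x)-Q(y)$. From now on a lattice is \emph{even} if $Q$ is integral on it, and \emph{self-dual} if it is even and $[\cdot,\cdot]$ is perfect. For an even lattice $L$, let $S_L$ be the span of the characteristic functions $1_{\mu+L}$ with $\mu\in L^\vee$. These spaces exhaust the Schwartz space. Additive characters are obtained from the standard character of $\A/\Q$ by composing with the trace, and additive Haar measures are self-dual.

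Fix $\overline\Q\subset\C$. The set of places of $\overline\Q$ carries the measure $dw$ for which the places above a place $u\mid p$ of a number field $H$ have mass $[H_u:\Q_p]/[H:\Q]$. Here $p\le\infty$.

\section{Hermitian spaces and modular forms}

In this section $U$ is a hermitian space over $\kk$. When $F=\Q$ we also allow a rational quadratic space of even dimension, with $\langle x,x\rangle=Q(x)$. Everything applies equally with $E/E^+$ in place of $\kk/F$.

\subsection{Theta functions and vector valued modular forms}\label{ss:forms}

Let $\omega$ be the Weil representation of $\SL_2(F\otimes\A_f)$ on $S(U)$. Let $\tau=u+iv$ have one coordinate $\tau_j$ in the upper half plane for each real place $j$ of $F$, and put $q^\alpha=e^{2\pi i\Tr(\alpha\tau)}$. A \emph{modular form of weight $\kappa$ for $U$} is a smooth function $H(\tau,\varphi)$ of moderate growth, linear in $\varphi\in S(U)$, such that
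\[
H(\gamma\tau,\omega(\gamma)\varphi)=\N(c\tau+d)^\kappa H(\tau,\varphi),\qquad\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(\co_F).
\]
We write $H=\sum_\alpha H_\alpha(v,\varphi)q^\alpha$. The lowering operator $\mathbf L_j$ acts on the coefficients as $v_j^2\,\partial/\partial v_j$. The raising operator in weight $k$ is $\mathbf R_j=2i\,\partial/\partial\tau_j+k/v_j$.

If $U$ is totally positive definite, put $\theta_U(\tau,\varphi)=\sum_{x\in U}\varphi(x)q^{\langle x,x\rangle}$. Suppose instead that $Q$ has exactly two negative directions, which lie at the place $j$. For a negative plane $z$ at $j$ let $R(x)=-Q(x_z)$, where $x_z$ is the projection of $x$ to $z$. The Siegel theta function is
\[
\Theta(\tau,z,\varphi)=v_j\sum_{x\in U}\varphi(x)e^{-4\pi v_jR(x)}q^{\langle x,x\rangle}.
\]

A \emph{cusp form of weight $\kappa$ with values in $S(U)$} is a holomorphic cusp form $g$ for the conjugate representation $\overline\omega$, taking values in a finite dimensional subspace. We put
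\[
\langle H,g\rangle_{\mathrm{Pet}}=\int H\big(\tau,\overline{g(\tau)}\big)\N(v)^{\kappa-2}\,du\,dv,
\]
where the integral is over a fundamental domain for $\SL_2(\co_F)$.

If $F=\Q$, every such $g$ is $\xi(f)=v^{-\kappa}\overline{\mathbf Lf}$ for a harmonic Maass form $f$ of weight $2-\kappa$ and representation $\omega$ \cite{BF}. We write $c(m)\in S(U)$ for the coefficients of its holomorphic part, and $c(m,x)$ for their values. For every holomorphic $H$ of weight $\kappa$ one has
\begin{equation}\label{duality}
\sum_\alpha H_\alpha(c(-\alpha))=\langle H,g\rangle_{\mathrm{Pet}}.
\end{equation}
If $F\ne\Q$ we take (\ref{duality}) as the definition of $g=\xi(f)$. Here $f$ is a finite family of elements $c(-\alpha)\in S(U)$, with $\alpha$ zero or totally positive. Every $g$ occurs, because the Fourier coefficients span the dual of any finite dimensional space of holomorphic forms.

We record two facts about a rational quadratic space $V$ of signature $(2\kappa-2,2)$. The first is the \emph{modularity criterion} of \cite[Theorem 3.1]{Bo2} and \cite{Mc}. Let $L\subset V$ be an even lattice, and for $m\ge0$ let $a_m$ be a functional on $S_L$ that kills $1_{\mu+L}$ unless $m\equiv Q(\mu)\bmod\Z$. Then $\sum a_mq^m$ is a holomorphic form of weight $\kappa$, provided that $\sum_ma_m(c(-m))=0$ for every weakly holomorphic $S_L$-valued $f$ of weight $2-\kappa$ with integer coefficients. The second is the following.

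\begin{lemma}\label{lem:poisson}
Let $\LL\subset V_p$ be self-dual, and let $V'$ be a positive definite space with an isometry $V'\otimes\A_f^p\cong V\otimes\A_f^p$. Then $V'_p$ contains no self-dual lattice. For any modular form $H$ of weight $\kappa$ for $V$ and any Schwartz function $\Delta$ on $V'_p$,
\begin{align*}
H(-1/\tau,\varphi^p\otimes1_\LL)&=-(\tau/i)^\kappa H(\tau,\widehat{\varphi}^p\otimes1_\LL),\\
\theta_{V'}(-1/\tau,\varphi^p\otimes\Delta)&=(\tau/i)^\kappa\,\theta_{V'}(\tau,\widehat{\varphi}^p\otimes\widehat\Delta).
\end{align*}
\end{lemma}

\begin{proof}
The archimedean Weil indices of $V'$ and $V$ are $i^\kappa$ and $i^{\kappa-2}$. By the product formula this gives the two transformation laws, and shows that $V'_p$ and $V_p$ have opposite Weil indices. A space containing a self-dual lattice has Weil index $1$.
\end{proof}

\subsection{Eisenstein series}

Let $U$ be an anisotropic hermitian space of signature $(r-1,1)$ at one real place and $(r,0)$ at the others. With $B$ the upper triangular subgroup of $\SL_2$, define by analytic continuation
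\[
E_U(\tau,s,\varphi)=\sum_{\gamma\in B(F)\backslash\SL_2(F)}(\omega(\gamma)\varphi)(0)\,\frac{\N(c\co_F+d\co_F)^s\,\N(\operatorname{Im}\gamma\tau)^{s/2}}{\N(c\tau+d)^r}.
\]
For a real place $j$, let $U^{(j)}$ be the space with the same finite part as $U$, signature $(r-1,1)$ at $j$, and signature $(r,0)$ elsewhere. Let $I_j(\tau,\varphi)$ be the mean of its Siegel theta function over the adelic quotient of its unitary group. Then
\begin{equation}\label{sw}
\mathbf L_jE_U'(\tau,0)=\begin{cases}I_j(\tau)&\text{if }r=1,\\ \frac12I_j(\tau)&\text{if }r\ge2.\end{cases}
\end{equation}
Indeed, $\mathbf L_jE_U(\tau,s)$ is $s/2$ times the coherent Eisenstein series of $U^{(j)}$. By the Siegel-Weil formula the latter has value $2I_j$ at $s=0$ if $r=1$, and value $I_j$ if $r\ge2$; see \cite{BKY} for the first case and \cite{Ich} and its references for the second.

\section{Divisors on unitary Shimura varieties}\label{s:div}

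Until Section \ref{ss:KR}, $V$ is any rational quadratic space of signature $(2\kappa-2,2)$. We use the integral models and special endomorphisms of \cite{MP} and \cite[\S4]{AGHM2}; the latter includes $p=2$.

\subsection{Special endomorphisms}

A \emph{point of $V$} is a $\overline\Q$-point $z$ of the inverse limit of the Shimura varieties for $\GSpin(V)$. It has a Kuga-Satake abelian variety $A$, up to isogeny, whose adelic Tate module is identified with the Clifford algebra $C(V)\otimes\A_f$. Each realization of $V$ acts on the corresponding homology of $A$. The de Rham realization contains the isotropic line $\mathrm{Fil}^1$, and we fix a basis vector $\eta$ of this line. To each place $w$ of $\overline\Q$ we attach a rational quadratic space $V_w$.

If $w$ is archimedean, $V_w$ is the Betti realization at the corresponding conjugate $z_w$ of $z$. The level structure identifies $V_w\otimes\A_f$ with $V\otimes\A_f$. The tautological bundle $\mathrm{Fil}^1$ is metrized by $\|\eta\|_w^2=-[\eta,\overline\eta]/(4\pi e^\gamma)$, where $\gamma$ is Euler's constant. Thus
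\begin{equation}\label{metric}
|[x,\eta]|_w^2\,\|\eta\|_w^{-2}=4\pi e^\gamma R(x),\qquad x\in V_w .
\end{equation}

If $w\mid p$ is finite, we assume that $A$ has good reduction at $w$. Then $V_w$ is the space of quasi-endomorphisms of the reduction whose $\ell$-adic and crystalline realizations lie in those of $V$. It is positive definite for $Q(x)=x\circ x$, and embeds isometrically in $V\otimes\A_f^p$.

In both cases $[x,\eta]$ is defined through the de Rham realization of $x$. It vanishes exactly on the space $V_+$ of special quasi-endomorphisms of $A$ itself. If $P$ is positive definite, then $z$ is also a point of $V\oplus P$, with the same $\eta$. Its abelian variety is $A\otimes_{C(V)}C(V\oplus P)$, and $(V\oplus P)_w=V_w\oplus P$.

\subsection{Lifting lengths}

Fix $w\mid p$, and normalize $\val(p)=1$. We work over a sufficiently large finite extension $\K$ of the completion of $\Q_p^{\mathrm{ur}}$. Its Galois group acts on $C(V_p)$ through $\GSpin(V_p)$. The space $V_p^{\mathrm{cr}}$ of Frobenius invariants in $D_{\mathrm{cris}}(V_p)$ contains $V_{w,p}=V_w\otimes\Q_p$. Its vectors with $[x,\eta]=0$ are the Galois invariants of $V_p$.

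Let $\LL\subset V_p$ be self-dual, and let $\mathcal G_\LL$ be the $p$-divisible group over $\co_\K$ with Tate module $C(\LL)$. Each $x\in V_p^{\mathrm{cr}}$ is a quasi-endomorphism of its special fiber. Put
\[
\ell_\LL(x)=\sup\{\val(a):a\in\co_\K,\ x\text{ is an endomorphism of }\mathcal G_\LL\text{ modulo }a\}\in[0,\infty].
\]
The elements of $\K\eta$ that act integrally on the de Rham homology of $\mathcal G_\LL$ have a generator $\eta_\LL$. Put $d_\LL=\val(\eta_\LL/\eta)$, and
\[
m_\LL(x)=\begin{cases}\ell_\LL(x)&\text{if }\ell_\LL(x)<\infty,\\ d_\LL&\text{otherwise.}\end{cases}
\]
These definitions use only the Galois action on $C(V_p)$. They therefore still make sense after adding to $V_p$, or removing from it, an orthogonal summand with trivial Galois action.

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item For $0<r<\infty$ the set $\{\ell_\LL\ge r\}$ is an even lattice in $V_p^{\mathrm{cr}}$. Moreover $\ell_\LL(x)=\infty$ if and only if $[x,\eta]=0$ and $x\in\LL$.
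\item If $\ell_\LL(x)\ge2$, then $\ell_\LL(x)=\val[x,\eta]+d_\LL$.
\item If $\LL=\LL_1\oplus\LL_2$ is an orthogonal sum and the Galois action on $\LL_2$ is trivial, then $m_\LL(x_1+x_2)=m_{\LL_1}(x_1)1_{\LL_2}(x_2)$.
\item Let $Q'$ be a Galois invariant $\Z_p$-valued quadratic form on $\LL$. If $\ell_\LL(x)>0$, then the crystalline realization of $Q'$ is integral at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The endomorphisms modulo $a$ form a finitely generated $\Z_p$-module. By Drinfeld's rigidity lemma it contains a nonzero multiple of every quasi-endomorphism. Evenness follows from $x\circ x=Q(x)$, and the last claim from Tate's theorem.

(2) The Hodge filtration of $\mathcal G_\LL$ is both the kernel and the image of $\eta_\LL$, and $\eta_\LL x\eta_\LL=[x,\eta_\LL]\eta_\LL$. So $x$ preserves the filtration modulo $a$ if and only if $a$ divides $[x,\eta_\LL]$. Now apply Grothendieck-Messing theory to the ideal $(p^2)$, whose divided powers are topologically nilpotent.

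(3) Elements of $\LL_2$ are endomorphisms over $\co_\K$. If $\ell_\LL(x_1+x_2)>0$, pairing with them shows that $x_2\in\LL_2$. Finally, $\mathcal G_\LL$ is a product of copies of $\mathcal G_{\LL_1}$, on which $x_1$ and $\eta$ act diagonally.

(4) Kisin's functor \cite[Theorem 1.2.1]{Ki} is a tensor functor compatible with symmetric powers. It attaches to $\LL$ a self-dual lattice $\LL_{\mathrm{cris}}\subset D_{\mathrm{cris}}(V_p)$ on which $Q'$ is integral. It also recovers the Dieudonn\'e module of $\mathcal G_\LL$ from its Tate module \cite[Theorem 2.1.1]{AGHM2}. The vectors preserving the Dieudonn\'e module therefore form an even lattice containing $\LL_{\mathrm{cris}}$. By self-duality it equals $\LL_{\mathrm{cris}}$, and so $x\in\LL_{\mathrm{cris}}$.
\end{proof}

Now let $L\subset V_p$ be any even lattice. Choose a quadratic space $P_p$, with trivial Galois action, and a self-dual $\LL\subset V_p\oplus P_p$ with $\LL\cap V_p=L$. One choice is $P_p=(V_p,-Q)$ and
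\begin{equation}\label{double}
\LL=\{(y,\lambda)\in L^\vee\oplus L^\vee:y-\lambda\in L\}.
\end{equation}
For $\lambda\in P_p$ the slice $1_\LL(\cdot+\lambda)$ is either zero or of the form $1_{\mu+L}$, and every $\mu\in L^\vee/L$ occurs. Define a linear functional $m^L(x,\cdot)$ on $S_L$ by
\begin{equation}\label{slice}
m^L\big(x,1_\LL(\cdot+\lambda)\big)=m_\LL(x+\lambda).
\end{equation}
This is well defined. The right hand side is unchanged when $\lambda$ is translated by $\LL\cap P_p$. By evenness it vanishes unless $\lambda\in(\LL\cap P_p)^\vee$, that is, unless the slice is nonzero.

The functional does not depend on $\LL$. Given two choices, add to each a copy of the other with trivial Galois action, which is harmless by Lemma \ref{lem:local}(3). The two ambient lattices are now isometric, and both contain $L$ primitively. Witt's theorem over local rings \cite[\S4]{Kn}, valid also for $p=2$, gives an isometry between them that fixes $L$. It induces a Galois equivariant isomorphism of Clifford algebras, and hence an isomorphism of $p$-divisible groups compatible with $x$ and $\eta$.

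\subsection{Borcherds products}

Assume $\kappa\ge2$. Let $L\subset V$ be an even lattice such that $\LL=L\otimes\Z_p$ is self-dual. Let $f$ be a weakly holomorphic $S_L$-valued form of weight $2-\kappa$ with integer coefficients, and let $\Phi(\cdot,f)$ be its regularized theta lift \cite{Bo1}. We use \cite[Theorem A]{HM} in the following form. After replacing $f$ by a positive multiple, there is a rational section $\Psi$ of $(\mathrm{Fil}^1)^{c(0,0)}$, on the smooth $\Z_{(p)}$-model of level $\GSpin(V)(\A_f)\cap C(\widehat L)^\times$, such that
\[
\operatorname{div}\Psi=\sum_{m>0}\sum_{\mu\in L^\vee/L}c(-m,\mu)\cZ(m,\mu),\qquad-\log\|\Psi\|^2=\Phi(\cdot,f).
\]
Here $\cZ(m,\mu)$ is the divisor classifying special quasi-endomorphisms $x$ in the coset $\mu$ with $Q(x)=m$.

Extend $\eta$ to a local generator $\tilde\eta$ of $\mathrm{Fil}^1$ near $z$, and extend each $x\in V_+$ by parallel transport. Define $\Psi_z$ as the value at $z$ of
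\[
\Psi\cdot\tilde\eta^{-c(0,0)}\prod_{0\ne x\in V_+}[x,\tilde\eta]^{-c(-Q(x),x)}.
\]
Only the linear terms of the functions $[x,\tilde\eta]$ matter, and these are algebraic. Hence $\Psi_z\in\overline\Q^\times$, and its formation commutes with Galois conjugation.

\begin{lemma}\label{lem:value}
For $w\mid p$ and for $w\mid\infty$, respectively,
\begin{align*}
\val_w(\Psi_z)&=\sum_{x\in V_w}c^p(-Q(x),x)\,m_\LL(x),\\
-\log|\Psi_z|_w^2&=\Phi(z_w,f)+\sum_{x\in V_+}c(-Q(x),x)\log\|\eta\|_w^2,
\end{align*}
where we have written $c(m)=c^p(m)\otimes1_\LL$.
\end{lemma}

\begin{proof}
Let $I$ be the ideal of the section $z$ in the completed local ring of the model over $\co_\K$. The branches of $\operatorname{div}\Psi$ there are the deformation loci of the nonzero $x\in V_w$ that are integral at $p$. A branch with $x\notin V_+$ contributes $\ell_\LL(x)$, and so does a branch with $x\in V_+$ and $x\notin\LL$.

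For $x\in V_+\cap\LL$ we argue as in \cite[Theorem 7.10]{BHY}. By Grothendieck-Messing theory, a local equation of the branch and $(\eta_\LL/\eta)[x,\tilde\eta]$ generate the same submodule of the free $\co_\K$-module $I/I^2$. This submodule is nonzero, since the branch is smooth in characteristic $0$. So the two linear terms differ by a unit, and the branch contributes $d_\LL$. The factor $\tilde\eta^{-c(0,0)}$ gives the term $x=0$.

The regularized integral $\Phi$ is defined at all points, including those on its divisor. As in \cite[Corollary 4.2]{BHY}, its value at $z_w$ is the limit at $z_w$ of
\[
\Phi(\cdot,f)+\sum_{0\ne x\in V_+}c(-Q(x),x)\log(4\pi e^\gamma R(x)).
\]
The second formula now follows from (\ref{metric}).
\end{proof}

\begin{proposition}\label{prop:fourier}
Let $\LL_i\subset V_p$ be finitely many self-dual lattices, and let $a_i$ be integers with $\sum a_i1_{\LL_i}=0$. Then $\Delta=\sum a_im_{\LL_i}$ is a Schwartz function on $V_{w,p}$. If $\dim V_w<\dim V$ then $\Delta=0$. Otherwise $\widehat\Delta=-\Delta$.
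\end{proposition}

\begin{proof}
By Lemma \ref{lem:local}, $\Delta$ has compact support. Fix $x_0$. If $\ell_{\LL_i}(x_0)$ is finite, then $m_{\LL_i}$ is constant near $x_0$. For the remaining $i$ we have $m_{\LL_i}(x)=d_{\LL_i}+\val[x,\eta]$ near $x_0$, where the last term is omitted if $[x,\eta]=0$. If there are such indices, they are those with $x_0\in\LL_i$, so their $a_i$ sum to zero. Hence $\Delta$ is locally constant.

View $z$ as a point of $V\oplus(E_8\otimes\Q)$. Fix an even lattice $L^p\subset V\otimes\A_f^p$. The lattices $(L^p\times\LL_i)\oplus E_8$ all have the same discriminant form. A weakly holomorphic form $f$ of weight $2-(\kappa+4)$ with sufficiently divisible integer coefficients therefore has a Borcherds product $\Psi_i$ for each $i$.

Since $\sum a_i=0$, the product $\prod\Psi_i^{a_i}$ is a rational function, defined over $\Q$, on the Shimura variety whose level is the intersection of the given levels. It has absolute value $1$, because the theta lift is linear in the Schwartz function. This Shimura variety is geometrically connected, as its level contains $\GSpin(E_8\otimes\widehat\Z)$, which has spinor norm $\widehat\Z^\times$. Hence the product is $\pm1$. The normalizing factors in the $\Psi_{i,z}$ cancel, and so $\prod\Psi_{i,z}^{a_i}=\pm1$.

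Take valuations at $w$ and use Lemmas \ref{lem:value} and \ref{lem:local}(3). The modularity criterion shows that $\varphi^p\mapsto\theta_{V_w}(\tau,\varphi^p\otimes\Delta)\,\theta_{E_8}(\tau)$ is modular of weight $\kappa+4$. Thus $\theta_{V_w}(\tau,\varphi^p\otimes\Delta)$ obeys the transformation law of $H(\tau,\varphi^p\otimes1_{\LL_i})$ for a form $H$ of weight $\kappa$.

If $\dim V_w<2\kappa$, this theta series also has a smaller weight on a congruence subgroup, so it vanishes. Otherwise Lemma \ref{lem:poisson} gives $\theta_{V_w}(\tau,\varphi^p\otimes(\Delta+\widehat\Delta))=0$. In both cases $\varphi^p$ is arbitrary. If it is the characteristic function of a small neighborhood of $x\in V_w$, then only $x$ contributes to the coefficient of $q^{Q(x)}$. Since $V_w$ is dense in $V_{w,p}$, the claim follows.
\end{proof}

\subsection{The distribution relation}

\begin{theorem}\label{thm:dist}
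If $L'\subset L$ are even lattices in $V_p$, then $m^{L'}(x,\varphi)=m^L(x,\varphi)$ for all $x\in V_{w,p}$ and $\varphi\in S_L$.
\end{theorem}

\begin{proof}
\emph{Step 1.} We may assume that $L'$ is the kernel of a surjection $L\to\mathbb F_p$. Embed $L$ in the lattice $\LL$ of (\ref{double}), and choose a positive definite rational space $P$ with completion $P_p$. Extend the surjection to $\LL$, and call the kernel $\LL'$. A self-dual lattice containing $\LL'$ primitively also contains $L'$ primitively. So (\ref{slice}) gives
\[
m^{\LL'}(x+\lambda,1_\LL)=m^{L'}\big(x,1_\LL(\cdot+\lambda)\big).
\]
Replacing $V$ by $V\oplus P$, we may therefore assume that $L$ is self-dual. We must show that $m_1=m_L$ and $m_2=m^{L'}(\cdot,1_L)$ are equal.

\emph{Step 2.} Write $L'=\{y\in L:[y,y_0]\in p\Z_p\}$. The lattice $U_1=E_8\otimes\Z_p$ is a sum of hyperbolic planes. Let $e_1,f_1$ and $e_2,f_2$ be standard bases of two of them. The vectors
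\[
a=y_0+e_1-Q(y_0)f_1,\qquad b=e_2
\]
are isotropic and orthogonal. Let $N\subset L\oplus U_1$ be the sublattice on which $[\cdot,a]$ and $[\cdot,b]$ are divisible by $p$. Then $N^\vee/N$ is a split quadratic space over $\mathbb F_p$, with hyperbolic pairs $(a/p,f_1)$ and $(b/p,f_2)$.

Its isotropic planes form two families of $p+1$ planes, and each nonzero isotropic vector lies in exactly one plane of each family. Hence the corresponding self-dual lattices satisfy $\sum a_i1_{\LL_i}=0$, where $a_i=\pm1$ according to the family.

Pairing with $f_1$ and $f_2$ shows that $N^\vee\cap V_p=L$. Also $N\cap V_p=L'$, and the image of $L$ in $N^\vee/N$ is the line through $f_1$. The two planes containing this line give the lattices $L\oplus U_1$ and $L\oplus U_2$, where $U_2$ is obtained from $U_1$ by replacing $e_2,f_2$ with $e_2/p,pf_2$. Every other $\LL_i$ meets $V_p$ in $L'$. Choose the signs so that $L\oplus U_1$ has coefficient $1$. Applying (\ref{slice}) to each $\LL_i$ gives
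\[
\sum_ia_im_{\LL_i}(x+\lambda)=\big(m_1(x)-m_2(x)\big)\big(1_{U_1}(\lambda)-1_{U_2}(\lambda)\big).
\]
The last factor is nonzero and equal to its Fourier transform. Now apply Proposition \ref{prop:fourier} to $V\oplus(E_8\otimes\Q)$. It shows that $\delta=m_1-m_2$ is a Schwartz function, and that either $\delta=0$, or $\dim V_w=\dim V$ and $\widehat\delta=-\delta$. Assume the latter.

\emph{Step 3.} Now $[x,\eta]\ne0$ for almost every $x$. We claim that, almost everywhere,
\begin{equation}\label{chain}
m_i=\frac1e\sum_{k\ge1}1_{M_{i,k}}
\end{equation}
for a decreasing chain of even lattices $M_{i,k}\subset V_{w,p}$, where $e$ is the ramification index of $\K$. For $m_1$ this is Lemma \ref{lem:local}(1).

For $m_2$, choose a self-dual $\MM\subset V_p\oplus P_p$ meeting $V_p$ in $L'$. Let $\Lambda_0=\MM\cap P_p$, and let $\Lambda_1$ be the projection of $\MM\cap(L\oplus P_p)$ to $P_p$. Then $\Lambda_1$ is even and $\Lambda_1/\Lambda_0\cong L/L'$. Put $u(x)=\max_{\lambda\in\Lambda_1}\ell_\MM(x+\lambda)$. For $r>0$, the set $\{u\ge r\}$ is the projection of an even lattice in $V_{w,p}\oplus\Lambda_1$, and so is an even lattice. Translating $\lambda$ by a vector at which the maximum is attained, the ultrametric inequality gives
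\[
m_2(x)=\sum_{\lambda\in\Lambda_1/\Lambda_0}\ell_\MM(x+\lambda)=\sum_{\lambda\in\Lambda_1/\Lambda_0}\min\{u(x),\ell_\MM(\lambda)\}.
\]
This is a strictly increasing function of $u(x)$ that vanishes at $0$, which proves (\ref{chain}).

\emph{Step 4.} The $m_i$ have logarithmic singularities, so they are integrable. By Step 2 the function $\nu=m_i+\widehat m_i$ is independent of $i$. Put $M_i=M_{i,1}$ and $c_i=\widehat m_i(0)$. The formula
\[
\widehat m_i=\frac1e\sum_k\operatorname{vol}(M_{i,k})1_{M_{i,k}^\vee}
\]
shows that $\widehat m_i\le c_i$, with equality exactly on $M_i^\vee$. Since $M_i\subset M_i^\vee$, we have, up to null sets,
\[
\{\nu>c_i\}=M_i,\qquad\{\nu\ge c_i\}=M_i^\vee,\qquad m_i=\max\{\nu-c_i,0\}.
\]
By Lemma \ref{lem:poisson} the lattice $M_i$ is not self-dual, so $\operatorname{vol}(M_i)<1<\operatorname{vol}(M_i^\vee)$. If $c_1<c_2$ then $M_2^\vee\subset M_1$, which is impossible. By symmetry $c_1=c_2$. Hence $\delta$ vanishes almost everywhere, and so it vanishes.
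\end{proof}

The $m^L$ therefore define one functional $m(x,\cdot)$ on the Schwartz space of $V_p$. For $x\in V_w$ define a functional on $S(V)$ by $m_w(x,\varphi_p\otimes\varphi^p)=m(x,\varphi_p)\varphi^p(x)$. It is rational on $\Q$-valued functions. For positive definite $P$, Lemma \ref{lem:local}(3) gives
\begin{equation}\label{pullback}
m_w(x+\lambda,\varphi)=m_w\big(x,\varphi(\cdot+\lambda)\big),\qquad\lambda\in P,\ \varphi\in S(V\oplus P).
\end{equation}

\subsection{The Kudla-Rapoport divisors}\label{ss:KR}

Return to the hermitian space $V$ of the introduction. As a rational quadratic space it has exactly two negative directions. Let $G\subset\GSpin(V)$ be the preimage of $\operatorname{Res}_{F/\Q}\mathrm U(V)$, and let $X_K$ be its Shimura variety over $\kk$, of level $K$. If $K\supset\widehat\Z^\times$, its coarse space is that of the unitary Shimura variety whose level is the image of $K$.

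Let $L\subset V$ be an even $\Z$-lattice. By \cite{Ni} there are a positive definite space $P$ and a self-dual $\Z$-lattice $L^\diamond\subset V\oplus P$ with $L^\diamond\cap V=L$. The Shimura variety of $L^\diamond$ has a smooth model $\mathcal M$ over $\Z$. For $K\subset C(\widehat L^\diamond)^\times$, let $\mathcal X$ be the normalization of $\mathcal M$ in $X_K$. Points with potentially good reduction everywhere, and in particular CM points, extend to integral points of $\mathcal X$. Finitely many such models are dominated by the normalization of the product of the $\mathcal M$'s. We identify two divisors if they have the same pullback to such a common model.

An element of norm one in $\kk$ lifts to the center of $G(\Q)$. It therefore acts as a quasi-automorphism of the Kuga-Satake abelian scheme over $X_K$, and by normality over $\mathcal X$. These elements span $\kk$. So conjugation makes the special quasi-endomorphisms orthogonal to $P$, at any geometric point, into a $\kk$-vector space, compatibly with all realizations. Define $\langle x,x\rangle\in F$ by
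\[
\Tr_{F/\Q}(a\langle x,x\rangle)=\tfrac12[ax,x]\qquad\text{for all }a\in F.
\]
It is locally constant in families, and totally positive if $x\ne0$.

Given $\mu\in L^\vee/L$, choose $\lambda\in P$ with $\mu+\lambda\in L^\diamond$. For $(\alpha,\mu)\ne(0,0)$, let $\cZ(\alpha,1_{\mu+L})\to\mathcal X$ classify special endomorphisms of the form $x+\lambda$, with $x\perp P$ and $\langle x,x\rangle=\alpha$. It is open and closed in the pullback of a special divisor of $\mathcal M$. Its generic fiber is the usual special divisor, which is empty unless $\alpha$ is totally positive. It therefore defines an effective Cartier divisor on $\mathcal X$. Finally, let $\cZ(0,1_L)$ be the pullback of the metrized cotautological bundle $(\mathrm{Fil}^1)^{-1}$, viewed as a divisor by means of a fixed rational section.

\begin{theorem}\label{thm:div}
\begin{enumerate}
\item These divisors are independent of the choices made, and extend to a linear map $\varphi\mapsto\cZ(\alpha,\varphi)$ on $S(V)$ that is equivariant for $G(\A_f)$.
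\item Let $\alpha\ne0$. At the generic point of any vertical component of $\cZ(\alpha,1_{\mu+L})$ on $\mathcal X$, the special quasi-endomorphisms span the $\ell$-adic realization of $V$. In other words, the component is supersingular.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $z$ have good reduction at $w$ and lie outside the generic fiber of the divisor. By the Serre-Tate theorem, the multiplicity of $\cZ(\alpha,1_{\mu+L})$ along $z$ at $w$ is the sum of $m_w(x,1_{\mu+L})$ over the $x\in V_w$ with $\langle x,x\rangle=\alpha$. Here $\eta$ is taken dual to the chosen rational section. By Theorem \ref{thm:dist}, a linear relation among characteristic functions of cosets gives a vertical divisor with multiplicity zero along all such $z$. On a normal flat model this divisor is zero, because each component of a special fiber contains the reduction of such a $z$ lying on no other component.

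A Hecke translation changes only the level structure of $z$. The number $m_w(x,\varphi)$ depends on the level structure only through the function that $\varphi$ induces on the \'etale realization of $V$. This gives the equivariance.

(2) Fix $p$, and choose $\ell\ne p$ completely split in $\kk$. At a geometric generic point of $\mathcal X_{\mathbb F_p}$ with a full level structure at $\ell$, the special quasi-endomorphisms orthogonal to $P$ span a nondegenerate free $\kk_\ell$-submodule of $V_\ell$. These submodules form finitely many orbits under a compact group. Their set is also stable under $\mathrm U(V_\ell)$, since Hecke correspondences at $\ell$ are finite \'etale over $\Z_{(p)}$. The orbit of a submodule of rank $0<a<n$ is a product of copies of $\mathrm{GL}_n/(\mathrm{GL}_a\times\mathrm{GL}_{n-a})$ over $\Q_\ell$, which is not compact. So the rank is $0$ or $n$.
\end{proof}

\section{Green functions for divisors}\label{s:green}

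In this section $z$ has good reduction everywhere. The space $V$ is either our hermitian space, or a rational quadratic space as in Section \ref{s:div}, in which case we take $F=\Q$.

\subsection{Kudla's Green functions}

For archimedean $w$, let $v_w$ be the coordinate of $v$ at the place of $F$ below $w$. This is the place where $V_w$ is indefinite. Following \cite{Ku1}, define $\widehat\cZ(\alpha,v,\varphi)$ by endowing $\cZ(\alpha,\varphi)$ with the function
\[
\Xi_\alpha(v,\varphi)=\sum_{\substack{0\ne x\in V_w\\ \langle x,x\rangle=\alpha}}\varphi(x)\,\Gamma(0,4\pi v_wR(x))-\delta_{\alpha,0}\,\varphi(0)\log v_w .
\]
For $\alpha=0$ this is added to the metric already carried by $\cZ(0,\varphi)$. Put
\[
i_w(x,v,\varphi)=\begin{cases}
m_w(x,\varphi)\log p&\text{if }w\mid p<\infty,\\
\frac12\varphi(x)\,\Gamma(0,4\pi v_wR(x))&\text{if }w\mid\infty,\ x\notin V_+,\\
\frac12\varphi(x)\log(\|\eta\|_w^2/v_w)&\text{if }w\mid\infty,\ x\in V_+,
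\end{cases}
\]
and define the formal series
\begin{equation}\label{series}
\cH_V(\tau,\varphi)=\int\sum_{x\in V_w}i_w(x,v,\varphi)\,q^{\langle x,x\rangle}\,dw .
\end{equation}
Each coefficient involves finitely many primes. By the product formula it does not depend on $\eta$.

In the hermitian case the coefficient of $q^\alpha$ is $h_z(\widehat\cZ(\alpha,v,\varphi))$. Indeed, as in Lemma \ref{lem:value}, adjunction identifies the restriction to $z$ of each branch containing $z$ with the cotautological bundle, and $m_w$ records the valuation of its section $\eta^{-1}$. The archimedean term follows from (\ref{metric}) and $\Gamma(0,t)=-\log t-\gamma+O(t)$.

Differentiating termwise gives
\begin{equation}\label{lower}
\mathbf L_j\cH_V=-\frac12\int_{w\mid j}\Theta(\tau,z_w)\,dw .
\end{equation}

\subsection{Regularized theta lifts}

Let $F=\Q$, and let $f$ be a harmonic Maass form of weight $2-\kappa$, where $2\kappa=\dim_\Q V\ge4$. Put $a_f=\sum_{x\in V_+}c(-Q(x),x)$ and
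\begin{align*}
h_z(f)={}&\int_{w\nmid\infty}\sum_{x\in V_w}m_w\big(x,c(-Q(x))\big)\log p\;dw\\
&+\frac12\int_{w\mid\infty}\big(\Phi(z_w,f)+a_f\log\|\eta\|_w^2\big)\,dw .
\end{align*}
In the hermitian case, define $\widehat\Theta(f)$ by endowing $\sum_{m\ge0}\cZ(m,c(-m))$ with the Green function $\Phi(\cdot,f)$. The same adjunction argument gives $h_z(\widehat\Theta(f))=h_z(f)$.

The next statement is the Stokes argument of \cite{Ku2,BY}.

\begin{proposition}\label{prop:stokes}
Let $H$ be a modular form of weight $\kappa$ such that $\cH_V-H=\sum_{m\ge0}D_mq^m$, with each $D_m$ independent of $v$. Then
\[
h_z(f)=\langle H,\xi(f)\rangle_{\mathrm{Pet}}+\sum_{m\ge0}D_m(c(-m)).
\]
\end{proposition}

\begin{proof}
We have $\mathbf LH=\mathbf L\cH_V$. Apply Stokes' theorem to $H(\tau,f(\tau))\,d\tau$ on the fundamental domain $\mathcal F_T$ truncated at height $T$. By (\ref{lower}), as $T\to\infty$,
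\[
\frac12\int_{w\mid\infty}\int_{\mathcal F_T}\Theta(\tau,z_w,f)\frac{du\,dv}{v^2}\,dw+\int_0^1H(u+iT,f)\,du=\langle H,\xi(f)\rangle_{\mathrm{Pet}}+o(1).
\]
By the definition of the regularization, the integral over $\mathcal F_T$ is $\Phi(z_w,f)+a_f\log T+o(1)$. The nonholomorphic part of $f$ decays exponentially, so the second term is $\sum_mH_m(T,c(-m))+o(1)$.

Now substitute (\ref{series}). The incomplete gamma functions contribute $o(1)$, since $c(m)=O(e^{C\sqrt m})$ and $R(x)\ge-Q(x)$. The archimedean terms with $x\in V_+$ contribute $\frac12a_f\int_{w\mid\infty}\log(\|\eta\|_w^2/T)\,dw$. The multiples of $\log T$ cancel, and the formula follows.
\end{proof}

\subsection{Automorphic Green functions in the compact case}

Let $F\ne\Q$. For $w\mid\infty$, the conjugate $X_w$ of $X_K$ is a Shimura variety for $V_w$ \cite[Chapter II]{Mi}. Its components are compact ball quotients. Let $\square$ be the invariant Laplacian. For $\alpha\ne0$, let $\Phi_\alpha(\varphi)$ be the unique Green function for $\cZ(\alpha,\varphi)$ that has constant Laplacian and mean zero on each component of each $X_w$. Put $\Phi_0=0$ and
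\[
b_\alpha(\varphi)=\lim_{v\to\infty}\Big(E'_{V,\alpha}(v,0,\varphi)-\tfrac12\delta_{\alpha,0}\,\varphi(0)\log\N(v)\Big).
\]
The limit exists by the proof below. Define $\widehat\Theta(f)$ by endowing $\sum_\alpha\cZ(\alpha,c(-\alpha))$ with the Green function
\[
\sum_\alpha\Big(\Phi_\alpha(c(-\alpha))+\frac2{[F:\Q]}\,b_\alpha(c(-\alpha))\Big).
\]
The constant is the analogue of Kudla's formula \cite{Ku2} for the mean of $\Phi(\cdot,f)$ when $F=\Q$. A normalization of this kind is used in \cite{Qiu}, and the comparison below is in the spirit of \cite{ES,Qiu}.

\begin{proposition}\label{prop:compact}
If $\cH_V$ is a modular form of weight $n$, then $h_z(\widehat\Theta(f))=\langle\cH_V,\xi(f)\rangle_{\mathrm{Pet}}$.
\end{proposition}

\begin{proof}
Fix $w\mid j$. We first check that $\Theta(\tau,\cdot)$ has mean $I_j(\tau)$ on every component of $X_w$. By strong approximation this mean is an average over a translate of the adelic quotient of $\mathrm{SU}(V_w)$. Its constant term is $v_j\varphi(0)$, since $V_w$ is anisotropic. Since $n\ge2$, each other coefficient is an orbital integral over the vectors of a fixed length. The determinant is surjective on the stabilizer of such a vector in $\mathrm U(V_w)$. So the orbital integral is invariant under the whole adelic unitary group, and the average equals $I_j$.

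Let $M_{j,\alpha}(v)$ be the mean of $\Xi_\alpha(v)$ on a component. It depends only on $v_j$, and $v_j^2\,\partial M_{j,\alpha}/\partial v_j=-I_{j,\alpha}$. It tends to $0$ as $v_j\to\infty$ if $\alpha\ne0$, and equals $-\varphi(0)\log v_j$ if $\alpha=0$. Hence it is the same for all components and all $w\mid j$. By (\ref{sw}), the left hand side of
\begin{equation}\label{means}
\frac12\sum_jM_{j,\alpha}(v)+E'_{V,\alpha}(v,0)=b_\alpha
\end{equation}
is independent of $v$, and letting $v\to\infty$ proves the equality.

Normalize $\square$ to be $\sum_k\partial_k\overline\partial_k$ at the center of the ball. For $\langle x,x\rangle=\alpha$, a computation at the center gives $\square R=\alpha_j+nR$ and $\sum_k|\partial_kR|^2=R(\alpha_j+R)$. Hence, with $t=4\pi v_j$,
\[
\square\,\Gamma(0,tR)\,q^\alpha=e^{-tR}\big(t(\alpha_j+R)+1-n\big)q^\alpha=-\mathbf R_j\big(v_je^{-tR}q^\alpha\big),
\]
where $\mathbf R_j$ acts in weight $n-2$. Let $Y(\tau,\cdot)$ be the solution of $\square Y=\Theta-I_j$ with mean zero on each component. Since $X_w$ is compact, $Y$ inherits the transformation law and the moderate growth of $\Theta$. For $\alpha\ne0$, the function $\Xi_\alpha+(\mathbf R_jY)_\alpha$ is a Green function with constant Laplacian. Therefore
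\[
\Xi_\alpha+(\mathbf R_jY)_\alpha=\Phi_\alpha+M_{j,\alpha}.
\]
This also holds for $\alpha=0$, as $Y_0=0$.

Now consider the modular form
\[
H=\cH_V+\frac12\sum_j\int_{w\mid j}\mathbf R_jY(\tau,z_w)\,dw+\frac1{[F:\Q]}E_V'(\tau,0).
\]
By (\ref{means}), $H_\alpha(\varphi)$ is the height of $z$ with respect to $\cZ(\alpha,\varphi)$ with Green function $\Phi_\alpha+2b_\alpha/[F:\Q]$. In particular $H$ is holomorphic, and (\ref{duality}) gives $h_z(\widehat\Theta(f))=\langle H,\xi(f)\rangle_{\mathrm{Pet}}$. Finally, Eisenstein series and images of raising operators are orthogonal to holomorphic cusp forms.
\end{proof}

\section{Complex multiplication cycles}

\subsection{CM points and their reductions}

Let $z$ be a CM point of $X$. By Theorem \ref{thm:div} we may apply a Hecke translation, and so assume that the Betti realization at $z$ is $V=W\oplus V_+$ with its standard level structure. By \cite{Za}, the endomorphisms of the Hodge structure $W$ form a CM field $E\supset\kk$, and $\dim_EW=1$. We embed $E$ in $\overline\Q$, compatibly with $\kk$, through its action on $\eta$ or the conjugate of that action. The hermitian form on $W$ is the trace of a unique $E$-hermitian form, which is negative at this embedding and positive at the other places. From now on $\langle x,x\rangle\in E^+$ refers to this form, and $\cH_W$ is the series (\ref{series}) formed over $E^+$, with $z$ viewed as a point of $W$.

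Let $T=\operatorname{Res}_{E^+/\Q}\mathrm U(W)$, and give $[T]=T(\Q)\backslash T(\A_f)$ volume $1$. The group $\operatorname{Gal}(\overline\Q/E)$ acts on $z$ by Hecke translations, through the reciprocity map $a\mapsto(a/\overline a)^{\pm1}$. By Hilbert's Theorem 90 this map is onto $[T]$. So averaging over the places $w$ above a place of $E$ is the same as fixing $w$ and averaging over the translates $t\varphi$ with $t\in[T]$.

Let $w$ lie above a finite prime $\mathfrak p\mid p$ of $E^+$. We use the following result of \cite[\S\S7.5--7.6]{AGHM2}, which for $E^+=\Q$ is in \cite[\S4]{AGHM1}. \emph{If $\mathfrak p$ splits in $E$, then $W_w=0$. Otherwise $W_w$ is the totally positive hermitian line $W^{(\mathfrak p)}$ that is isomorphic to $W$ at every finite prime except $\mathfrak p$.} This concerns only isogeny classes, and holds for every $\mathfrak p$.

Suppose $\mathfrak p$ is nonsplit. The inertia group at $w$ acts on $W_p$ through the compact group $T_\mathfrak p=\mathrm U(W_\mathfrak p)$. By Lemma \ref{lem:local}(3) and Theorem \ref{thm:dist}, there is a factorization
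\[
m_w(x,\varphi_\mathfrak p\otimes\varphi^\mathfrak p)=m_\mathfrak p(x,\varphi_\mathfrak p)\,\varphi^\mathfrak p(x),
\]
where $m_\mathfrak p(\cdot,\varphi_\mathfrak p)$ is a function on $W^{(\mathfrak p)}_\mathfrak p$. Let $\overline m_\mathfrak p(x,\varphi_\mathfrak p)$ be the mean of $m_\mathfrak p(x,t\varphi_\mathfrak p)$ over $t\in T_\mathfrak p$. Elements of $T(\Q)$ lift to quasi-automorphisms of $A$, so $m_w(tx,t\varphi)=m_w(x,\varphi)$ for $t\in T(\Q)$ and $x\ne0$. As $T(\Q)$ is dense in $T_\mathfrak p$, the function $\overline m_\mathfrak p$ is $T_\mathfrak p$-invariant in $x\ne0$.

\subsection{Comparison of Fourier coefficients}

For nonsplit $\mathfrak p$, let $e_\mathfrak p$ and $\mathfrak d$ be the ramification index and the different of $E^+_\mathfrak p/\Q_p$. Let $\phi$ be a Schwartz function on $W_\mathfrak p$. For nonzero $t\in E_\mathfrak p^+$, let $\phi^\flat(t)$ be the mean of $\phi$ on $\{y:\langle y,y\rangle=t\}$, or $0$ if this set is empty. For $\beta\ne0$ put
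\[
J_k(\beta,\phi)=\text{the mean of $\phi^\flat$ on }\beta+\mathfrak p^k\mathfrak d^{-1}.
\]
This vanishes for large $k$ if $W_\mathfrak p$ does not represent $\beta$. For nonzero $x\in W_\mathfrak p^{(\mathfrak p)}$ define
\[
\delta_\mathfrak p(x,\phi)=e_\mathfrak p\,\overline m_\mathfrak p(x,\phi)-\sum_{k\ge0}J_k(\langle x,x\rangle,\phi).
\]

\begin{proposition}\label{prop:diff}
The series $D=[E:\Q]\,\cH_W+E_W'(\tau,0)$ is given by
\[
D(\tau,\varphi)=D_0(\varphi)+\sum_{\mathfrak p\ \mathrm{nonsplit}}2\log\N(\mathfrak p)\int_{[T]}\sum_{0\ne x\in W^{(\mathfrak p)}}\delta_\mathfrak p(x,\varphi_\mathfrak p)\,(t\varphi^\mathfrak p)(x)\,q^{\langle x,x\rangle}\,dt,
\]
where $D_0$ is independent of $v$.
\end{proposition}

\begin{proof}
The places above a real place $j$ of $E^+$ have mass $2/[E:\Q]$. So (\ref{sw}) and (\ref{lower}) give $\mathbf L_jD=0$, and all coefficients $D_\beta$ are constant. If $\beta_j<0$, both summands of $D_\beta$ tend to $0$ as $v_j\to\infty$, and so $D_\beta=0$.

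Let $\beta$ be totally positive. The set of finite primes at which $W$ does not represent $\beta$ has odd cardinality. If it has more than one element, then no $W_w$ represents $\beta$, and at least two local Whittaker functions vanish at $s=0$. Thus $D_\beta=0$.

Suppose the set is $\{\mathfrak p\}$. Then $W_w$ represents $\beta$ exactly when $w\mid\mathfrak p$. Choose $x_\beta\in W^{(\mathfrak p)}$ of length $\beta$, and put
\[
O_\beta=\int_{[T]}\sum_{\langle x,x\rangle=\beta}(t\varphi^\mathfrak p)(x)\,dt .
\]
The places above $\mathfrak p$ have mass $2[E_\mathfrak p^+:\Q_p]/[E:\Q]$, and so
\[
[E:\Q]\,\cH_{W,\beta}=2\log\N(\mathfrak p)\cdot e_\mathfrak p\,\overline m_\mathfrak p(x_\beta,\varphi_\mathfrak p)\cdot O_\beta .
\]

Let $\psi$ be the additive character and $\epsilon$ the Weil index of $W_\mathfrak p$. The local Whittaker function at $\mathfrak p$ is
\begin{multline*}
\epsilon\int_{E_\mathfrak p^+}\max(1,|b|)^{-s}\int_{W_\mathfrak p}\varphi_\mathfrak p(y)\,\psi\big(b(\langle y,y\rangle-\beta)\big)\,dy\,db\\
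=\epsilon\rho\,(1-\N(\mathfrak p)^{-s})\sum_{k\ge0}\N(\mathfrak p)^{-ks}J_k(\beta,\varphi_\mathfrak p).
\end{multline*}
Here we have expanded $\max(1,|b|)^{-s}$ in the functions $1_{\mathfrak p^{-k}}(b)$. The number $\rho$ is the density of the image of $dy$ under $y\mapsto\langle y,y\rangle$ on the represented values, which is constant by homogeneity. The derivative at $s=0$ is $\epsilon\rho\log\N(\mathfrak p)\sum_kJ_k(\beta,\varphi_\mathfrak p)$.

The space $W_\mathfrak p^{(\mathfrak p)}$ is a rescaling of $W_\mathfrak p$. It has the same $\rho$ and Weil index $-\epsilon$. Let $\phi$ be a Schwartz function on it that equals $1$ on the vectors of length $\beta$. By the same formula, its Whittaker function has value $-\epsilon\rho$ at $s=0$. By the Siegel-Weil formula, the coherent Eisenstein series of $\phi\otimes\varphi^\mathfrak p$ has $\beta$-th coefficient $2O_\beta$. Its local factors away from $\mathfrak p$ are those of $E_W$. Hence
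\[
E'_{W,\beta}=-2\log\N(\mathfrak p)\cdot\sum_{k\ge0}J_k(\beta,\varphi_\mathfrak p)\cdot O_\beta.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:delta}
\begin{enumerate}
\item The function $\delta_\mathfrak p(\cdot,\phi)$ extends to a $T_\mathfrak p$-invariant Schwartz function on $W_\mathfrak p^{(\mathfrak p)}$. It is $\Q$-valued if $\phi$ is.
\item Let $L\subset W_\mathfrak p$ be an $\co_E$-stable lattice on which $\langle y,y\rangle\in\mathfrak d^{-1}$, and let $\lambda\in L^\vee$. Then $\delta_\mathfrak p(x,1_{\lambda+L})=0$ unless $\langle x,x\rangle-\langle\lambda,\lambda\rangle\in\mathfrak d^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The field $E$ acts on $\eta$ through an embedding that induces $\mathfrak p$. So the functional $[\cdot,\eta]$ on $W_{w,p}$, which is nonzero, factors through $W_\mathfrak p^{(\mathfrak p)}$, and $e_\mathfrak p\val[x,\eta]-\frac12\ord_\mathfrak p\langle x,x\rangle$ is constant on the nonzero vectors of that space. Both terms of $\delta_\mathfrak p$ are therefore locally constant for $x\ne0$. They are also $T_\mathfrak p$-invariant, of bounded support, and rational when $\phi$ is. It remains to show that each has the form
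\[
\tfrac12\phi(0)\ord_\mathfrak p\langle x,x\rangle+\mathrm{const}
\]
for small $x\ne0$.

For the first term this follows from Lemma \ref{lem:local}. Indeed, $m_\mathfrak p(x,1_{\mu+L})$ is constant near $0$ if $\mu\notin L$, and is $\val[x,\eta]$ plus a constant if $\mu\in L$.

For the second, let $\mathcal N$ be the set of values represented by $W_\mathfrak p$. Choose $k_0\ge0$ so that $\phi^\flat=\phi(0)1_\mathcal N$ on $\mathfrak p^{k_0}\mathfrak d^{-1}$, and let $\beta$ lie in this ideal. The terms with $k<k_0$ do not depend on $\beta$. Multiply $\beta$ by a norm of valuation $r\ge0$. The sum then increases by $\phi(0)$ times the sum of the densities of $\mathcal N$ in $r$ consecutive fractional ideals. If $\mathfrak p$ ramifies in $E$, each density is $1/2$. If $\mathfrak p$ is inert, then $r$ is even and two consecutive densities add up to $1$. In both cases the increase is $\phi(0)r/2$, as required.

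(2) The form $\langle y,y\rangle-\langle\lambda,\lambda\rangle$ is $\mathfrak d^{-1}$-valued on the lattice (\ref{double}). This proves the claim for the $J_k$. For $m_\mathfrak p$, apply Lemma \ref{lem:local}(4) to the forms $\Tr\big(a(\langle y,y\rangle-\langle\lambda,\lambda\rangle)\big)$ with $a\in\co_{E^+_\mathfrak p}$. Averaging over $T_\mathfrak p$ changes neither $L$ nor $\langle\lambda,\lambda\rangle$.
\end{proof}

\section{The intersection formula}

\subsection{The case of a hermitian line}

\begin{theorem}\label{thm:main}
For every $\varphi\in S(W)$ we have $[E:\Q]\,\cH_W(\tau,\varphi)=-E_W'(\tau,0,\varphi)$.
\end{theorem}

\begin{proof}
Fix a prime $p$ and a $\Q$-linear map $\pi:\C\to\Q$ with $\pi(\log p)=1$ and $\pi(\log\ell)=0$ for all primes $\ell\ne p$. Define $\pi D$ by applying $\pi$ to the coefficients of $D(\tau,\varphi)$ for $\Q$-valued $\varphi$, and extending $\C$-linearly in $\varphi$.

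Let $L=\bigoplus_{\mathfrak p\mid p}L_\mathfrak p\subset W_p$ be an $\co_E$-stable lattice on which $\langle y,y\rangle$ lies in the inverse different. It may be taken arbitrarily small. Choose a positive definite rational space $P$ with $P_p=(W_p,-Q)$. Let $\LL=\bigoplus_\mathfrak p\LL_\mathfrak p\subset W_p\oplus P_p$ be the lattice (\ref{double}), and write $\LL=\LL_\mathfrak p\oplus\LL^\mathfrak p$.

\emph{Step 1.} View $z$ as a point of the rational quadratic space $W\oplus P$. By (\ref{pullback}) its height series is $\cH_W\otimes\theta_P$, with $\cH_W$ restricted to the diagonal. Let $f$ be weakly holomorphic, with sufficiently divisible integer coefficients of the form $c^p(m)\otimes1_\LL$. By Lemma \ref{lem:value}, the contributions of $p$ and $\infty$ to $h_z(f)$ are the same as their contributions to
\[
-\int\log|\Psi_z|_w\,dw=0.
\]
In both expressions each other prime $\ell$ contributes a rational multiple of $\log\ell$. Hence $\pi(h_z(f))=0$.

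Apply Proposition \ref{prop:stokes} with $H=-E_W'(\tau,0)\otimes\theta_P/[E:\Q]$ and $\xi(f)=0$. The modularity criterion then shows that
\[
\varphi^p\mapsto(\pi D\otimes\theta_P)(\tau,\varphi^p\otimes1_\LL)
\]
is modular of weight $\kappa=\frac12\dim(W\oplus P)$. The support condition in the criterion holds for $H$ by modularity, and for the height series by Lemma \ref{lem:local}(1).

\emph{Step 2.} For nonsplit $\mathfrak p\mid p$, Lemma \ref{lem:delta} gives a Schwartz function
\[
\Delta_\mathfrak p(x,\lambda)=\delta_\mathfrak p(x,1_{\lambda+L_\mathfrak p})\,1_{L_\mathfrak p^\vee}(\lambda)
\]
on $W_\mathfrak p^{(\mathfrak p)}\oplus(W_\mathfrak p,-Q)$. By Proposition \ref{prop:diff}, the series of Step 1 is the sum of
\begin{equation}\label{thetas}
\sum_{\substack{\mathfrak p\mid p\\ \mathrm{nonsplit}}}2\pi(\log\N(\mathfrak p))\int_{[T]}\theta_{W^{(\mathfrak p)}\oplus P}\big(\tau,\,t(\varphi^p\otimes\Delta_\mathfrak p\otimes1_{\LL^\mathfrak p})\big)\,dt
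\end{equation}
and a theta series of $P$, which accounts for the terms with $x=0$. On a congruence subgroup, (\ref{thetas}) has weight $\kappa$ and the theta series of $P$ has smaller weight. So the latter is zero. Lemma \ref{lem:poisson} now shows that (\ref{thetas}) vanishes for all $\varphi^p$ once each $\Delta_\mathfrak p$ is replaced by $\Delta'_\mathfrak p=\Delta_\mathfrak p+\widehat\Delta_\mathfrak p$.

Fix $\mathfrak p$ and a rational vector $(x,\lambda)\in W^{(\mathfrak p)}\oplus P$ with $x\ne0$, whose component at the other primes above $p$ lies in $\LL^\mathfrak p$. Let $\varphi^p$ be the characteristic function of a neighborhood of $(x,\lambda)$. By positivity, only finitely many pairs $(\langle x',x'\rangle,\lambda')\in E^+\times P$ contribute to the coefficient of $q^{Q(x)+Q(\lambda)}$. If the neighborhood is small enough, only $(\langle x,x\rangle,\lambda)$ does. The value $\langle x,x\rangle$ determines $\mathfrak p$, and $\Delta'_\mathfrak p$ is $T_\mathfrak p$-invariant. So the coefficient is a positive multiple of $\Delta'_\mathfrak p(x,\lambda)$. By weak approximation, $\widehat\Delta_\mathfrak p=-\Delta_\mathfrak p$.

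\emph{Step 3.} The form $\langle x,x\rangle-\langle\lambda,\lambda\rangle$ is anisotropic over $E_\mathfrak p^+$, because the two hermitian lines are not isomorphic. So the set $M$ on which it takes values in $\mathfrak d^{-1}$ is an even lattice. It is not self-dual, since otherwise $M\oplus\LL^\mathfrak p$ would contradict Lemma \ref{lem:poisson}.

By Lemma \ref{lem:delta}(2), $\Delta_\mathfrak p$ is supported on $M$. Hence $\Delta_\mathfrak p=-\widehat\Delta_\mathfrak p$ is invariant under translation by $M^\vee\supsetneq M$. A function supported on $M$ with this invariance is zero. Since $L$ is arbitrarily small, $\delta_\mathfrak p=0$.

\emph{Step 4.} The theta series of $P$ that was shown to vanish in Step 2 is now
\[
\sum_{\lambda\in P}\pi D_0\big((\varphi^p\otimes1_\LL)(\cdot+\lambda)\big)\,q^{Q(\lambda)}.
\]
Isolate one $\lambda$ by the choice of $\varphi^p$, and let $L$ and $\lambda$ vary. This gives $\pi(D_0(\varphi))=0$ for all $\Q$-valued $\varphi\in S(W)$. The logarithms of the primes are linearly independent over $\Q$, so a complex number killed by every choice of $p$ and $\pi$ is zero. Hence $D_0=0$, and $D=0$ by Proposition \ref{prop:diff}.
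\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
At every place $w$ we have $V_w=W_w\oplus V_+$. By (\ref{pullback}) and the equality $R(x+\lambda)=R(x)$,
\[
i_w(x+\lambda,v,\varphi)=i_w\big(x,v,\varphi(\cdot+\lambda)\big)\qquad\text{for }x\in W_w,\ \lambda\in V_+ .
\]
The $F$-valued length of $x+\lambda$ is $\Tr_{E^+/F}\langle x,x\rangle+\langle\lambda,\lambda\rangle$. Hence $\cH_V=\cH_W\otimes\theta_{V_+}$, with $\cH_W$ restricted from $E^+$ to $F$. Theorem \ref{thm:main} gives
\[
\cH_V=-\frac1{[E:\Q]}\,E_W'(\tau,0)\otimes\theta_{V_+},
\]
which is Theorem \ref{B}. In particular $\cH_V$ is a modular form. Apply Proposition \ref{prop:stokes} with $H=\cH_V$ if $F=\Q$, and Proposition \ref{prop:compact} if $F\ne\Q$. In both cases
\[
h_z\big(\widehat\Theta(f)\big)=\langle\cH_V,g\rangle_{\mathrm{Pet}}=-\frac1{[E:\Q]}\,L'(g,z,0).\qedhere
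\]
\end{proof}

\end{document}
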